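\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\allowdisplaybreaks

\def\e{\varepsilon}
\def\f{\phi}
\def\g{\gamma}
\def\G{\Gamma}
\def\om{\omega}
\def\la{\lambda}
\def\E{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\cO{\mathcal{O}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\brac}[1]{\left(#1\right)}
\newcommand{\Merge}{\textsc{Merge}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{The exact length of the longest cycle in a sparse random digraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be the length of the longest directed cycle in the random digraph $D_{n,p}$, $p=c/n$, where $c>1$ is any constant. We show that $L$ differs from the largest number of vertices covered by disjoint cycles by an amount that is bounded in probability. If cycles of length at most $\om$ are forbidden in the cover, where $\om\to\infty$ arbitrarily slowly, then w.h.p.\ the two quantities are equal. We also give a polynomial time algorithm that w.h.p.\ finds a longest cycle and certifies that there is no longer one.
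\end{abstract}

\section{Introduction}
Let $D=D_{n,p}$ be the random digraph on $[n]$ in which each ordered pair is an arc independently with probability $p$. Our subject is the length $L$ of its longest directed cycle when $p=c/n$ and $c>1$ is constant. Throughout this range $L$ is linear in $n$ w.h.p., see Ajtai, Koml\'os and Szemer\'edi \cite{AKS} and Krivelevich and Sudakov \cite{KS}. Krivelevich, Lubetzky and Sudakov \cite{KLS} proved that w.h.p.\ $L\geq (1-(2+\e_c)e^{-c})n$, where $\e_c\to0$ as $c\to\infty$. Anastos and Frieze \cite{AF2} described $L$ up to an error of $o(n)$ for sufficiently large $c$, and deduced that $L/n$ converges. They proved the undirected analogue in \cite{AF1}. Anastos \cite{A} extended that to $c\geq 20$, and Anastos, Erde, Kang and Pfenninger \cite{AEKP} obtained a central limit theorem in the same range. These descriptions of the longest cycle all need a large average degree.

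In this paper we determine $L$ exactly, and we do so for every $c>1$. A {\em cover} is a set of vertex disjoint directed cycles, and its {\em size} is the number of vertices on them. Let $C=C(D)$ be the maximum size of a cover. Let $C_\om=C_\om(D)$ be the maximum size of a cover whose cycles all have length greater than $\om$. We write $O_p(1)$ for a random variable that is bounded in probability.

\begin{theorem}\label{th1}
Let $p=c/n$ where $c>1$ is a constant.
\begin{enumerate}[(a)]
\item $C-L=O_p(1)$.
\item If $\om\to\infty$ and $\om=o(n)$ then w.h.p.\ $L=C_\om$.
\end{enumerate}
\end{theorem}
The error in (a) cannot be replaced by a constant, since for each fixed $k\ge2$ the probability that $D$ has an isolated $k$-cycle is bounded away from zero. Finding a longest cycle is NP-hard in general, but our proof is constructive.

\begin{theorem}\label{th2}
For every constant $c>1$ there is a randomized polynomial time algorithm that either outputs a longest directed cycle of its input or reports failure. On $D_{n,c/n}$ it succeeds w.h.p.
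\end{theorem}

Computing $C$ is an assignment problem. The comparison of tours with assignments goes back to Karp \cite{K79}, who studied the random asymmetric traveling salesperson problem. For that problem Frieze, Karp and Reed \cite{FKR} showed that the two optima agree w.h.p.\ when the average number of zero cost arcs at a vertex tends to infinity, and Bell and Frieze \cite{BF} give a quasi-polynomial exact algorithm for continuous costs.

{\bf Notation:} Let $B$ be the bipartite graph with a {\em row} $v^+$ and a {\em column} $v^-$ for each vertex $v$. Each arc $(v,w)$ gives an edge $v^+w^-$, and each vertex gives an {\em idle} edge $v^+v^-$. We identify covers with perfect matchings of $B$, where the idle edges mark the uncovered vertices. A cover of size $C$ is {\em optimal}.

Given an integer function $\f$ on the rows and columns, put $a(v)=\f(v^-)$ and $b(v)=\f(v^+)$. The {\em slack} of the arc $(v,w)$ is $b(v)-a(w)$, and the slack of the idle edge at $v$ is $1+b(v)-a(v)$. An edge with slack zero is {\em tight}. We call $\f$ a {\em potential} if all slacks are non-negative and there is a perfect matching of tight edges. By linear programming duality, potentials exist. For any potential, the optimal covers are exactly the tight perfect matchings, and
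\begin{equation}\label{dual}
\sum_v(1+b(v)-a(v))=C.
\end{equation}
Translates and pointwise maxima of potentials are again potentials.

For an optimal cover $M$, let $G_M$ be the digraph whose vertices are the $n$ edges of $M$. It has an arc from $e$ to $e'\neq e$ when a tight edge joins the row of $e$ to the column of $e'$. A directed cycle of $G_M$ is an alternating cycle of $B$, and {\em flipping} it gives another optimal cover. These cycles do not depend on the choice of potential.

Our main structural result is that optimal covers are very flexible.
\begin{theorem}\label{th3}
There are constants $\kappa,\ell_0>0$ such that w.h.p.\ the following holds. For every optimal cover $M$ and every set $Z$ of at most $\kappa n$ vertices of $G_M$, the digraph $G_M-Z$ contains (i) a strong component with at least $\kappa n$ vertices and (ii) a directed cycle of even length at most $\ell_0\log n$.
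\end{theorem}
We use this flexibility to merge the cycles of an optimal cover at no cost.
\begin{theorem}\label{th4}
There is a randomized procedure $\Merge(D,\om)$, running in polynomial time for $\om\leq\log\log\log n$, with the following property. For every $\e>0$ there is an $h$ such that, for every fixed $\om\geq0$ and all large $n$, the following has probability at least $1-\e$. If $C_\om=C$ then $\Merge(D,\om)$ returns a cycle of length at least $C-h$, and of length exactly $C$ when $\om\geq h$.
\end{theorem}
It is important that $h$ does not depend on $\om$. We deduce Theorems \ref{th1} and \ref{th2} in Section \ref{sec2}, and prove Theorems \ref{th3} and \ref{th4} in Sections \ref{sec3} and \ref{sec4}.

The idea behind Theorem \ref{th3} is as follows. If nearly optimal covers were rigid, then the cavity equations for $B$ would give a continuum of orbits joining two saddles of an explicit map of the plane. Ushiki \cite{U} showed that this is impossible for entire diffeomorphisms. Our map has logarithmic singularities, and in the appendix we obtain the same conclusion by analytic continuation along a Brownian path. Constants may depend on $c$ throughout, and we obtain no explicit values for them.

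\subsection{Structure of $D$}
From now on each loop is also present with probability $p$. There are no loops with probability $e^{-c}+o(1)$, so all four theorems carry over to the usual model.

Let $\la=\log n$. Let $\rho\in(0,1)$ satisfy $\rho=1-e^{-c\rho}$, and recall that $ce^{-c\rho}<1$. Let $\cO$ be the set of vertices that can be reached from at least $\rho n/2$ vertices, and let $\cI$ be the set of vertices that can reach at least $\rho n/2$ vertices. The following hold w.h.p.
\begin{enumerate}[{\bf P1}]
\item $\cO$ and $\cI$ have size $(\rho+o(1))n$. Their intersection is a strong component of size $(\rho^2+o(1))n$, which reaches all of $\cO$ and is reached from all of $\cI$. Only $o(n)$ other vertices lie on cycles. Also $L\geq4\alpha n$ for a constant $\alpha>0$.
\item All degrees are at most $\la$ and there are at most $(c+1)n$ arcs. The underlying multigraph has $n^{o(1)}$ cycles of length at most $10\sqrt\la$, and they are vertex disjoint. In particular every cover has $o(n)$ cycles.
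\item For each fixed $\eta>0$ there is a $\delta>0$ such that every set of $s\leq\delta n$ vertices spans at most $(1+\eta)s$ arcs.
\item For each fixed $\e>0$ there is a $\g>0$ such that the following holds whenever $|A|,|W|\leq\g n$. If $A$ reaches at least $\e n$ vertices in $D-W$, then it reaches all but $\e n$ vertices of $\cO$ in $D-W$. The same holds for $\cI$ with the arcs reversed.
\end{enumerate}
For {\bf P1} see Karp \cite{K90} and \cite{KS}. Properties {\bf P2} and {\bf P3} are standard moment calculations.

For {\bf P4}, fix $A,W$ and explore from $A$ one vertex at a time. The search stops at size $s$ only if a $Bin(n-|A\cup W|,1-(1-p)^s)$ variable is at most $s$. Now $1-e^{-cx}>x$ on $(0,\rho)$. So for $\e n\leq s\leq(\rho-\e/3)n$ this has probability $e^{-\Omega(n)}$, uniformly for small $\g$. In the same way, a given set of $\g n+1$ vertices reaches more than $(\rho+\e/3)n$ vertices of $D$ with probability $e^{-\Omega(n)}$. For small $\g$ both bounds survive a union bound. Applying the second to $A$ together with one vertex of $\cO\cap\cI$ gives {\bf P4}.

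Fix a potential. The {\em level} of a tight arc $(v,w)$ is $b(v)=a(w)$. Define
\[
R_t=\set{v:a(v)\leq t\leq b(v)},\qquad W_t=R_t\cap R_{t+1}.
\]
A vertex is {\em essential} if $a(v)\leq b(v)$. Its idle edge is not tight, so every optimal cover contains it. Along a cycle of an optimal cover, the level falls by one at each inessential vertex and does not fall at an essential vertex. It follows that
\begin{equation}\label{alt}
\text{on each such cycle, vertices of $R_t$ and arcs of level $t$ alternate.}
\end{equation}
So every optimal cover has $|R_t|$ arcs of level $t$, and $\sum_t|W_t|\leq n$. A potential is {\em centered} if $0$ is a median of the levels of these arcs. It is {\em balanced} if at least $\alpha n$ of them have level at most $0$ and at least $\alpha n$ have level at least $0$. We use the same terms for subdigraphs of $D$.

\begin{lemma}\label{levels}
For every small $\e>0$ there is a $\g>0$ such that w.h.p.\ the following holds. Let $|Z|\leq\g n$ and let $\f$ be a potential of $D-Z$. Let $N$ consist of at most $\g n$ disjoint paths and cycles of $D-Z$, and let $t$ satisfy $|W_t|\leq\g n$.
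\begin{enumerate}[(a)]
\item If at least $\e n$ vertices of $N$ have $b\leq t$, then all but $\e n$ vertices of $\cO$ have $a,b\leq t$. If at least $\e n$ vertices of $N$ have $a>t$, then all but $\e n$ vertices of $\cI$ have $a,b>t$. The two hypotheses cannot both hold.
\item If $\f$ is balanced, then all but $\e n$ vertices of $\cO$ have $a,b\leq1/\g$, and all but $\e n$ vertices of $\cI$ have $a,b\geq-1/\g$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $b(v)\leq t$, then every out-neighbor of $v$ outside $Z\cup W_t$ has $a\leq t$, and hence $b\leq t$. Now $N-W_t$ has at most $2\g n$ components. In each of them, the vertices with $b\leq t$ can all be reached from one such vertex. Let $A$ consist of these starting vertices, and apply {\bf P4} with $W=Z\cup W_t$ and $\e/2$. This gives the first statement of (a), and the second is symmetric. The two conclusions contradict each other on $\cO\cap\cI$.

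For (b), take $N$ to be an optimal cover of $D-Z$, and note that fewer than $1/\g$ levels have $|W_t|>\g n$.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{sec2}
Theorem \ref{th1}(a) is the case $\om=0$ of Theorem \ref{th4}.

An {\em $\om$-transversal} is a set $E$ formed by choosing one arc from each cycle of $D$ of length at most $\om$. Clearly $C_\om(D)=\max_EC(D-E)$. We first check that the digraphs $D-E$ are not too different from $D$.

\begin{lemma}\label{transv}
For fixed $\om$ and $\e>0$ there is a $K$ such that, for large $n$ and every function $f$ from digraphs to $[0,1]$,
\[
\E\min\Big\{1,\sum_Ef(D-E)\Big\}\leq\e+K\,\E f(D),
\]
where the sum is over $\om$-transversals.
\end{lemma}
\begin{proof}
For a large constant $m$ the following has probability at least $1-\e$: there are at most $m$ cycles of length at most $\om$, they are disjoint, and there are at most $mn$ paths of length less than $\om$. In this case each arc of $E$ closes one of at most $mn$ paths of $D'=D-E$. Also $\Pr(D)=\Pr(D')(p/(1-p))^{|E|}$. So we can take $K=\sum_{j\leq m}(2cm)^j$.
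\end{proof}

Fix $\e>0$ and choose $k$ such that $\Pr(C-L>k)\leq\e$. We define constants $0=\om_0<\om_1<\dots<\om_{k+1}$ in turn. Given $\om_i$, Theorem \ref{th4} and Lemma \ref{transv} let us choose $\om_{i+1}$ so large that the following has probability at least $1-\e/(k+1)$. For every $\om_i$-transversal $E$ with $C_{\om_{i+1}}(D-E)=C(D-E)$, the call $\Merge(D-E,\om_{i+1})$ returns a cycle of length $C(D-E)$.

With probability at least $1-2\e-o(1)$ this holds for all $i\leq k$, and also
\[
C=C_{\om_0}\geq C_{\om_1}\geq\dots\geq C_{\om_{k+1}}\geq L\geq C-k.
\]
Then $C_{\om_i}=C_{\om_{i+1}}$ for some $i\leq k$. Take a cover that attains $C_{\om_{i+1}}$, and an $\om_i$-transversal $E$ that avoids it. This cover is optimal in $D-E$, and so $\Merge(D-E,\om_{i+1})$ returns a cycle of length $C_{\om_i}$. If $\om\to\infty$ and $\om=o(n)$, then
\[
L\geq C_{\om_i}\geq C_\om\geq L.
\]
Since $\e$ is arbitrary, this proves Theorem \ref{th1}(b).

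For Theorem \ref{th2}, let $\om^*=\lfloor\log\log\log n\rfloor$. The algorithm gives up if some degree exceeds $\la$, or if more than $\sqrt\la$ cycles have length at most $\om^*$. This has probability $o(1)$. Otherwise there are $n^{o(1)}$ transversals, and it computes $C_{\om^*}$ by solving an assignment problem for each. It then runs $\Merge(D-E,\om')$ for all $\om<\om'\leq\om^*$ and all $\om$-transversals $E$. We have just seen that w.h.p.\ one of these calls returns a cycle of length $C_{\om^*}$. Such a cycle is certainly a longest cycle, and the algorithm outputs it. If there is none, it reports failure. \qed

\section{Proof of Theorem \ref{th3}}\label{sec3}
A {\em profile} is a sequence $(x_k,y_k)_{k\in\mathbb Z}$ in $[0,1]^2$, with $x_k$ non-increasing and $y_k$ non-decreasing, such that
\begin{equation}\label{rec}
x_k=e^{-cy_k}(1-e^{-cx_{k-1}}),\qquad y_k=e^{-cx_k}(1-e^{-cy_{k+1}}).
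\end{equation}
\begin{lemma}\label{countable}
For every $c>1$ there are only countably many profiles.
\end{lemma}
The proof does not involve random graphs and is given in the appendix.

\subsection{A monomer-dimer model}
For a large constant $\beta$, let $\theta=e^{-\beta}$ and $\nu=e^{-\beta^2}$. Choose a random matching $N$ of $B$ with probability proportional to $\theta^i\nu^{2j}$, where $N$ has $i$ idle edges and $j$ unmatched rows. Such a matching corresponds to $j$ paths and some cycles of $D$, which are disjoint and have $n-i$ vertices in all. Let $\mu(e)=\Pr(e\in N\mid D)$. There are at most $2^{(c+2)n}$ matchings. Comparing weights with that of an optimal cover shows that with probability $1-o(1)$,
\begin{equation}\label{near}
n-i\geq C-(c+2)n/\beta\quad\text{and}\quad j\leq n/\beta.
\end{equation}

We recall the local description of this model, following Heilmann and Lieb \cite{HL}, Bordenave, Lelarge and Salez \cite{BLS} and Alberici and Contucci \cite{AC}. For a vertex $x$ of $B$, let $r_x$ be the partition function of $B-x$ divided by that of $B$. Then
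\[
r_x=\Big(\nu+\sum_yw_{xy}r'_y\Big)^{-1},
\]
where $w_{xy}\in\set{1,\theta}$ is the weight of the edge $xy$ and $r'_y$ is computed in $B-x$. The vertex $x$ is unmatched with probability $\nu r_x$, and $\mu(xy)=w_{xy}r_xr'_y$.

Truncating this recursion at even and at odd depths gives monotone bounds on $r_x$ from the two sides. On the Galton--Watson tree that is the local limit of $B$, these bounds have the same limit. Indeed, the truncations are analytic for $\Re\nu>0$ and bounded by $1/\Re\nu$, so both limits are analytic there by Vitali's theorem. They agree for large real $\nu$, where the recursion is a contraction in $L^1$.

So the empirical distribution of the values of $\mu$ at a row converges in probability to the corresponding distribution on the tree. Reversing the arcs shows that rows and columns have the same limiting ratio $X$. It satisfies
\begin{equation}\label{rde}
X\overset{d}{=}\brac{\nu+\sum_{i\leq P}Y_i+\frac{\theta}{\nu+\sum_{i\leq P'}X_i}}^{-1},
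\end{equation}
where $P,P'$ are Poisson with mean $c$, the $X_i,Y_i$ are copies of $X$, and all are independent. The $i$th out-arc of the row has probability $Y_i$ times the RHS of \eqref{rde}. By \eqref{near}, $\E(\nu X)\leq1/\beta$.

\begin{lemma}\label{ties}
There is a $\delta_0>0$ such that, for arbitrarily large $\beta$, a row of the tree has three edges with $\mu\geq\delta_0$ with probability at least $\delta_0$.
\end{lemma}
\begin{proof}
Suppose not. We let $\beta\to\infty$, passing to subsequences when needed. By Lemma \ref{countable} there is a $\xi\in(0,\rho)$ that is not the value $x_0$ of any profile. Choose $s=s(\beta)$ with
\[
\Pr(X>s)\leq\xi\leq\Pr(X\geq s).
\]
Say that $u=u(\beta)$ is {\em attained} if $\Pr(X\geq u)$ is bounded away from zero. We make three observations about \eqref{rde}.
\begin{enumerate}[(a)]
\item If $u$ is attained then so is $\frac12\min\set{1/\nu,u/\theta}$. To see this, take $P=0$ and $P'=1$.
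\item $\Pr(X\geq\theta^k/\nu)\to0$ for every fixed $k\geq1$. Otherwise (a) shows that $2^{-k}/\nu$ is attained along a subsequence, which contradicts $\E(\nu X)\to0$.
\item If $\nu\leq\theta^2/u$ and $\Pr(X\geq\theta^2/u)\to0$, then
\[
\Pr(X\geq u/2\theta)\geq\Pr\Big(\nu+\sum_{i\le P'}X_i\geq u\Big)-o(1).
\]
This is because $\nu+\sum_{i\le P}Y_i\leq\theta/u$ with probability $1-o(1)$.
\end{enumerate}
Starting from $u=\nu$, (b) and (c) give $\Pr(X\geq\nu(2\theta)^{-k})\geq\rho-o(1)$ by induction on $k\geq1$. So for every fixed $k$ we eventually have $\nu\theta^{-k}\leq s\leq\theta^k/\nu$.

Next, we may assume that $\theta^2/s$ is attained. Otherwise (c) would give $\Pr(X>s)\geq1-e^{-c\xi}-o(1)>\xi$. It now follows from (a) that every member of
\[
\cU=\set{\theta^ks,\ \theta^k/s:k\in\mathbb Z}
\]
is attained. Also $\nu=o(u)$ for every $u\in\cU$.

We claim that
\begin{equation}\label{noatom}
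\Pr(u/A\leq X\leq Au)\to0\quad\text{for all $u\in\cU$ and all fixed $A>1$}.
\end{equation}
If not, then with probability bounded away from zero we have $P=3$, all three $Y_i$ lie in $[u/A,Au]$, and some $X_i\geq1/u$. Each of the three out-arcs then has probability at least $(u/A)/(\nu+3Au+\theta u)\geq1/(4A^2)$. This contradicts our supposition.

By \eqref{noatom}, each $X_i$ and $Y_i$ is either much larger or much smaller than any given member of $\cU$. So, up to an event of probability $o(1)$, the RHS of \eqref{rde} is at least $u\in\cU$ exactly when every $Y_i<1/u$ and some $X_i\geq\theta u$. Therefore
\[
x_k=\lim\Pr(X\geq\theta^{-k}s),\qquad y_k=\lim\Pr(X\geq\theta^k/s)
\]
satisfy \eqref{rec}. This is a profile with $x_0=\xi$, a contradiction.
\end{proof}

\begin{lemma}\label{excess}
There is a $\delta>0$ such that, for arbitrarily large $\beta$, w.h.p.\ $B$ has a subgraph $F$ with $|E(F)|\geq|V(F)|+\delta n$ and with $\mu\geq\delta$ on every edge.
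\end{lemma}
\begin{proof}
After decreasing $\delta_0$, Lemma \ref{ties} shows that w.h.p.\ at least $\delta_0n$ rows have three edges with $\mu\geq\delta_0$. Fix a small $\eta_0<\delta_0$. By the pigeonhole principle, one of the first $\lceil20(c+2)/\delta_0\rceil$ numbers $\eta=\eta_0,\eta_0^3,\eta_0^9,\dots$ is such that at most $\delta_0n/20$ edges have $\mu\in[\eta^3,\eta)$. Let $F$ be formed by the edges with $\eta\leq\mu\leq1-\eta$. It has at least $\delta_0n$ vertices of degree three or more.

Consider a vertex of degree one in $F$. Either it meets an edge with $\mu\in[\eta^3,\eta)$, or it has degree at least $1/(2\eta^2)$ in $B$, or it is unmatched with probability at least $\eta/2$. If $\eta_0$ is small and then $\beta$ is large, there are at most $\delta_0n/2$ such vertices. Hence $2(|E(F)|-|V(F)|)\geq\delta_0n/2$.
\end{proof}

\subsection{A large strong component}
We now pass from nearly optimal matchings to optimal ones.
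\begin{lemma}\label{slack}
For every $\e>0$, if $\beta$ is large then w.h.p.\ the following holds for every potential. Each matching $N$ that satisfies \eqref{near} has at most $\e n$ edges that are not tight.
\end{lemma}
\begin{proof}
We may assume that $\e$ is small. Take $\g$ from Lemma \ref{levels} for $\e'=\e/5$, and view $N$ as a system of paths and cycles. Let $t_1$ be the least $t$ such that at least $\e'n$ vertices of $N$ have $b\leq t$. Let $t_2$ be the greatest $t$ such that at least $\e'n$ of them have $a>t$. By Lemma \ref{levels}(a), $|W_t|>\g n$ for $t_1\leq t\leq t_2$. So $t_2+1-t_1\leq1/\g$.

Shorten each path until its first vertex has $a\leq t_2+1$ and its last vertex has $b\geq t_1$, or until it is empty. At most $2\e'n$ vertices are removed, and we make them idle. Call the result $N'$. By \eqref{dual}, the total slack of its edges is
\[
C-|V(N')|+\sum_{\text{paths}}\big(a(\text{first})-b(\text{last})\big)\leq\frac{(c+2)n}{\beta}+2\e'n+\frac n{\beta\g}\leq3\e'n.
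\]
Slacks are non-negative integers, and $N$ has at most $2\e'n$ edges outside $N'$.
\end{proof}

We prove part (i) of the theorem with a constant $\kappa_0$ in place of $\kappa$. Take $\delta$ from Lemma \ref{excess}, and let $\delta_1$ be given by {\bf P3} for $\eta=\delta/8$. Put $k=\lceil5/\delta_1\rceil$ and
\[
\kappa_0=\min\set{\frac{\delta_1}4,\frac{\delta^2}{8(k+1)}}.
\]
Choose $\beta\geq1/\kappa_0$ so that Lemma \ref{excess} applies and Lemma \ref{slack} applies with $\e=\kappa_0$.

Suppose that $|Z|\leq\kappa_0n$ and that every strong component of $G_M-Z$ has fewer than $\kappa_0n$ vertices. Order the components topologically, and group them into at most $k$ consecutive blocks of size at most $\delta_1n/2$. We regard a block also as a set of rows and columns.

Let $N$ satisfy \eqref{near}. The tight edges of $N\setminus M$ that avoid $Z$ form disjoint directed paths and cycles in $G_M-Z$. A path can only end at a row that is unmatched, or is matched by an edge that is not tight, or is matched into $Z$. So there are at most $3\kappa_0n$ paths. A path changes block fewer than $k$ times, and a cycle never does. Hence at most $3(k+1)\kappa_0n$ edges of $N$ fail to lie inside a block.

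Taking expectations, at most $4(k+1)\kappa_0n/\delta\leq\delta n/2$ edges of $F$ fail to lie inside a block. On the other hand, contracting idle edges and using {\bf P3} shows that any $s\leq\delta_1n$ vertices of $B$ span at most $(1+\delta/8)s$ edges. Thus $|E(F)|\leq|V(F)|+\delta n/4+\delta n/2$. This contradicts Lemma \ref{excess}.

\subsection{An even cycle}
We prove (ii) with $\kappa=\kappa_0/2$. Let $\eta=\kappa/(1+\log_2(1/\kappa_0))$, and begin with $G_M-Z$ as a single piece. Suppose that a piece $H$ with at least $\kappa_0n$ vertices contains a set $S$, $|S|\leq|H|/2$, with fewer than $\eta|S|$ out-neighbors in $H\setminus S$. Then delete those neighbors, and split what remains of $H$ into $S$ and its complement. Do the same for in-neighbors.

A vertex lies in such a set $S$ at most $1+\log_2(1/\kappa_0)$ times, so at most $\kappa n$ vertices are ever deleted. Each strong component of what is left lies in one piece. By (i), the process therefore ends with a piece $H$ of size at least $\kappa_0n$ that cannot be split.

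By {\bf P2} there are $h_1,h_2,h_3\in H$ whose neighborhoods of radius $\sqrt\la$ in the graph underlying $G_M$ are disjoint trees. Let $O_i$ and $I_i$ be the out-ball and the in-ball of radius $\lceil\log^2\la\rceil$ about $h_i$ in $H$. Their sizes lie between $\la^2$ and $\exp\set{\log^4\la}$.

We construct paths $P_{ij}$ from $h_i$ to $h_j$ of length $O(\la)$, for the six pairs $i\neq j$ in turn. Apart from its ends, $P_{ij}$ is required to avoid
\begin{enumerate}[(a)]
\item the earlier paths $P_{i'j'}$ with $i'\neq i$ and $j'\neq j$, and
\item the four balls other than $O_i$ and $I_j$.
\end{enumerate}
No forbidden vertex lies in $O_i\cup I_j$. Grow $O_i$ outwards, avoiding forbidden vertices. Up to radius $\sqrt\la$ only the $O(\la)$ vertices in (a) can get in the way, so each step multiplies the size by at least $1+\eta/2$. By then the set is much larger than all the balls in (b). So it keeps growing at this rate until it contains more than half of $H$. The same is true of $I_j$ grown inwards. The two sets meet, and this gives $P_{ij}$.

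We now have three cycles $P_{ij}P_{ji}$, and two cycles $P_{12}P_{23}P_{31}$ and $P_{13}P_{32}P_{21}$. The first three have the same total length as the last two, so they cannot all be odd. (This is the odd double cycle argument of Seymour and Thomassen \cite{ST}.) \qed

\section{Proof of Theorem \ref{th4}}\label{sec4}
As in Karp \cite{K79} and Cooper and Frieze \cite{CF}, we start from a cover, absorb its short cycles and then join the long ones. The difference is that every change must keep the cover optimal.

\subsection{The levels of a potential}
For a subdigraph $D'$, let $S_K^+(D')$ be the set of vertices with $b\leq K$ in {\em every} balanced potential of $D'$. Let $S_K^-(D')$ be the set of those with $a\geq-K$ in every balanced potential. Call a set $Z$ {\em removable} if it is a union of cycles and uncovered vertices of some optimal cover. In that case a potential of $D$ restricts to a potential of $D-Z$.

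\begin{lemma}\label{envelope}
For every $\e>0$ there are $K,\g>0$ such that w.h.p.\ every removable $Z$ with $|Z|\leq\g n$ satisfies
\[
|\cO\setminus S_K^+(D-Z)|\leq\e n\quad\text{and}\quad|\cI\setminus S_K^-(D-Z)|\leq\e n.
\]
\end{lemma}
\begin{proof}
We may assume that $\e<\kappa/10$. Take $\g\leq\min\set{\alpha,\kappa}$ from Lemma \ref{levels} and put $K_0=1/\g$. Let $M$ be a cover that shows $Z$ to be removable. Delete from $G_M$ the edges of $M$ at vertices of $Z$. By Theorem \ref{th3}(i), a strong component $J$ of size at least $\kappa n$ remains.

All edges of $B$ used by $J$ lie in optimal covers of $D-Z$. So any two potentials of $D-Z$ differ by a constant on $J$. Each row of $J$ belongs to a vertex that lies on a cycle, so all but $o(n)$ of these vertices are in $\cO\cap\cI$. By Lemma \ref{levels}(b), two balanced potentials both have $|b|\leq K_0$ at some row of $J$. They therefore differ by at most $2K_0$ on $J$.

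Put $K=5K_0$. For each vertex of $D-Z$ outside $S_K^+(D-Z)$, choose a balanced potential in which it has $b>K$. Let $\psi$ be the maximum of these and of a fixed balanced potential $\f_0$. Then $\psi\leq\f_0+2K_0$ on $J$. Some translate $\psi-d$ is balanced, and so $\psi-d\geq\f_0-2K_0$ on $J$. Hence $d\leq4K_0$. Applying Lemma \ref{levels}(b) to $\psi-d$ gives the first inequality. The second is symmetric.
\end{proof}

The next lemma shows that a long cycle of an optimal cover has to visit the central levels.
\begin{lemma}\label{far}
There is a constant $K$ such that the following holds for every fixed $m\geq0$. Consider the cycles that belong to some optimal cover and have, in some centered potential, at most $m$ arcs with level in $[-K,K]$. Their total length is $O_p(1)$.
\end{lemma}
\begin{proof}
Choose $\e$ with $ce^{-c(\rho-2\e)}<1$, and let $K_0$ and $\g\leq\alpha$ be given by Lemma \ref{envelope}. If $K\geq K_0$ is large then, by {\bf P1} and Lemma \ref{levels}(b), w.h.p.\ every cycle $\G$ in question has length at most $\g n$. A centered potential of $D$ then restricts to a balanced potential of $D-\G$. The sets $S^\pm=S^\pm_{K_0}(D-\G)$ depend only on $D-\G$, and they have size at least $(\rho-2\e)n$.

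Call an arc of $\G$ high, low or middle according as its level is above $K$, below $-K$, or neither. The head of a high arc has no in-neighbor in $S^+$. The tail of a low arc has no out-neighbor in $S^-$. The expected total length of the cycles with these properties is at most
\begin{equation}\label{firstmom}
\sum_{\ell\geq1}c^\ell\cdot2(\ell+1)^{2m}\cdot e^{-c(\rho-2\e)(\ell-m)}=O(1).
\end{equation}
{\bf Explanation for \eqref{firstmom}:} There are at most $n^\ell/\ell$ choices for a cycle of length $\ell$, and each is present with probability $p^\ell$. A high arc cannot be followed directly by a low arc, so there are at most $2(\ell+1)^{2m}$ ways to assign the three types. Given $D-\G$ and the types, at least $(\ell-m)(\rho-2\e)n$ specified pairs must be non-arcs.
\end{proof}

We also need to know that the central levels are well connected to each other.
\begin{lemma}\label{populated}
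For all $K,\e>0$ there is a $\g>0$ such that, with probability at least $1-\e$ for large $n$, every centered potential has $|W_t|\geq\g n$ for all $|t|\leq K$.
\end{lemma}
\begin{proof}
We treat $0\leq t\leq K$. Negative $t$ is handled by reversing the arcs. Let $K_0$ be given by Lemma \ref{envelope} for $\e_1=\e\rho^3/20$, and fix an integer $m>K+K_0$.

A {\em fork} consists of a vertex $u$ of out-degree two and two paths from $u$ to vertices $w_1,w_2$. The paths meet only at $u$. Each has $m$ inner vertices, and these have in-degree and out-degree one in $D$. The expected number of forks is $(\delta+o(1))n$ for some $\delta>0$. Up to an arbitrarily small proportion of vertices, membership of $\cO$ and $\cI$ is decided by bounded neighborhoods. So w.h.p.\ there are $(\rho^3\delta+o(1))n$ forks with $u\in\cO$ and $w_1,w_2\in\cI$.

Let $Z_i$ be the set of inner vertices of the $i$th path. Let $\cI_i\subseteq\cI$ be defined like $\cI$, but with the last arc of this path deleted. Note that $w_i\in\cI$ implies $w_i\in\cI_i$. Put $T_i=\cI_i\setminus S_{K_0}^-(D-Z_i)$. Call the fork {\em bad} if $w_i\in T_i$ and $|T_i|\leq\e_1n$ for some $i$. Given everything else, $T_i$ is fixed and $w_i$ is uniform on $n-O(1)$ vertices. So the expected number of bad forks is at most $(2\e_1+o(1))\delta n$. By the Markov inequality, with probability at least $1-\e/4$ there are at least $\rho^3\delta n/2$ forks with $u\in\cO$ and $w_1,w_2\in\cI$ that are not bad.

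In such a fork, an optimal cover leaves one of the sets $Z_i$ uncovered. This $Z_i$ is removable, so $|T_i|\leq\e_1n$, and hence $w_i\in S^-_{K_0}(D-Z_i)$. A centered potential therefore has $a(w_i)\geq-K_0$. The idle edges of $Z_i$ are tight, and so $b(u)\geq m-K_0>K$.

Thus a constant proportion of $\cO$ has $b>K$. For small enough $\g$, Lemma \ref{levels}(a) now rules out $|W_t|\leq\g n$ for $0\leq t\leq K$.
\end{proof}

\subsection{A model of $D$}\label{model}
The procedure begins by giving the columns uniformly random labels from $[n]$. We can then describe $D$ by two independent objects. One is a random bipartite graph of arcs between labelled rows and columns. The other is a uniformly random {\em pairing} of columns with rows, whose pairs are the vertices of $D$. In the construction that follows, ties are broken using only the labels.

Let $\cL$ be the list of cycles of $D$ of length at most $\om$, and suppose that $C_\om=C$. Let $M$ be the lexicographically first optimal cover that contains no member of $\cL$. It can be found by examining all $\om$-transversals. Let $\f$ be obtained by centering the largest potential that is everywhere non-positive.

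Cutting the cycles of $M$ at their essential vertices divides them into paths, which we call {\em runs}. The level falls by one at each inner vertex of a run. Choose $K_0$ by Lemma \ref{levels}(b) so that at most $\kappa n/5$ arcs of $M$ have level outside $[-K_0,K_0]$. Put $K_1=3K_0+1$. If a run leaves $[-K_1,K_1]$ then at least half of its arcs are outside $[-K_0,K_0]$.

We discard a run if it leaves $[-K_1,K_1]$, or if it meets $V(\cL)$. We also discard it if its first row is joined to its last column by a second path of tight arcs through inessential vertices. Such a path has the same length as the run, so it creates a short cycle in the underlying multigraph. By {\bf P2}, w.h.p.\ the discarded runs contain at most $\kappa n/2$ arcs.

{\bf Construction of the switches}\\
Start with $Z$ equal to the set of arcs on discarded runs. While $G_M-Z$ has an even cycle of length at most $\ell_0\la$, choose one and call it a {\em switch}. Add to $Z$ its vertices and all arcs of the runs that it meets. These are the {\em runs of the switch}. Each search takes polynomial time by the color-coding algorithm of Alon, Yuster and Zwick \cite{AYZ}, which finds a directed cycle of given length $k$, if there is one, in time $2^{O(k)}n^{O(1)}$.

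By Theorem \ref{th3}(ii), w.h.p.\ this continues until $|Z|>\kappa n$. Flipping a switch preserves the number of idle edges, so at least half of its vertices are arcs of $M$. Hence the switches contain at least $\kappa n/(4K_1+4)$ arcs of $M$. The most popular level among these arcs contains at least $\kappa_1n$ of them, where $\kappa_1=\kappa/(4K_1+4)^2$. We translate $\f$, by at most $K_1$, so that this level becomes $0$.

Put $R'_t=R_t\setminus V(\cL)$. Cutting at $R_t'$ divides the cycles of $M$ that meet $R'_t$ into paths, which we call {\em $t$-segments}.
\begin{lemma}\label{invariance}
Pair the columns of $R'_t$ with the rows of $R'_t$ in any other way, keeping the same list $\cL$. Then $\f$, $M$, the runs, the switches and the $t$-segments are unchanged, as objects on the labelled rows and columns.
\end{lemma}
\begin{proof}
The old and the new idle edges all have $a\leq t\leq b$, so they have positive slack. Hence $\f$ is still a potential, and it has the same tight edges. The largest non-positive potential is the unique optimum of a linear program, namely to maximize the sum of all values subject to non-positivity, non-negative slacks and tightness on $M$. We have changed only constraints that are not tight at this optimum, so it remains the optimum. Everything else was defined from this potential, its tight edges, $\cL$ and the pairing outside $R'_t$.
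\end{proof}

Let $\cF_t$ record the bipartite graph, the list $\cL$, the rows and columns of $R'_t$, and the pairing outside $R'_t$. By Lemma \ref{invariance}, given $\cF_t$ the pairing on $R'_t$ is uniform among those that create no further cycle of length at most $\om$. We view this pairing as a permutation of the $t$-segments.

\begin{lemma}\label{swap}
Fix $m\geq0$ and suppose that all row and column degrees are at most $\la$. Let $U$ be a set of at least $\sqrt n$ $t$-segments that is determined by $\cF_t$. Given $\cF_t$, the expected total length of the cycles of $M$ that meet $R'_t$ and contain at most $m$ members of $U$ is at most $2(m+1)n/|U|$.
\end{lemma}
\begin{proof}
Suppose that the segment $x$ lies on such a cycle. Choose $y\in U$ on another cycle, such that the first vertices of $x$ and $y$ are at distance more than $\om$ in the underlying graph. There are at least $|U|/2$ choices. Exchange the columns that precede $x$ and $y$. This creates no cycle of $D$ of length at most $\om$. In the new pairing, $y$ is one of the first $m+1$ members of $U$ seen on starting from $x$. So each new pairing arises at most $m+1$ times. The probability that $x$ lies on such a cycle is therefore at most $2(m+1)/|U|$. Multiply by the length of $x$ and sum over $x$.
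\end{proof}

For statements that hold w.h.p.\ we can ignore the restriction on the pairing. Fix a list $\cL$ of disjoint labelled cycles of bounded total length. Let $\Pr^*$ be the law in which their arcs and pairs are present and everything else is random, with $M$ and the switches defined from this fixed list. Under $\Pr^*$, the permutation of the $t$-segments is exactly uniform given $\cF_t$. The true law given $\cL$ is $\Pr^*$ conditioned on there being no other cycle of length at most $\om$. For fixed $\om$ this event has probability bounded away from zero, by the Harris inequality. So an event with $\Pr^*$-probability $o(1)$ has true conditional probability $o(1)$.

\subsection{The cycles that the switches miss}
Fix $\e>0$. Let $K$ be the constant of Lemma \ref{far} plus $2K_1$. Let $\cE$ be the event that the construction above succeeds, that $|W_t|\geq\g n$ for $|t|\leq K$, and that $\cL$ consists of disjoint cycles with at most $m$ vertices in all. By Lemma \ref{populated} we can choose $\g=\g(\e)$ and $m=m(\e,\om)$ so that the probability that $C_\om=C$ and $\cE$ fails is at most $\e/4$. We work on $\cE$ from now on.

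Let $U_t$ be the set of $t$-segments that contain an arc of level $0$. Let $A,A'$ be runs of switches, possibly equal. Call the pair $(A,A')$ {\em linked} if $M$ leads from the end of $A$ to the start of $A'$ without passing a vertex of $R'_0$, the two endpoints included. A switch is {\em good} if no pair of its runs is linked. The runs of a good switch lie on distinct $0$-segments, and we call these segments its {\em support}.

\begin{lemma}\label{mixing}
Let $\g_1=\kappa_1(\g/2)^K/2$. W.h.p.\ on $\cE$,
\begin{enumerate}[(a)]
\item $|U_t|\geq\g_1n$ for all $|t|\leq K$;
\item there are at most $n\la$ linked pairs, and all but $\la^2$ switches are good.
\end{enumerate}
\end{lemma}
\begin{proof}
We work under $\Pr^*$. By \eqref{alt}, $|U_0|=|R_0'|\geq\kappa_1n-m$.

Let $0\leq t<K$ and condition on $\cF_t$. At least $\g n-m$ rows of $R_t'$ have $b>t$. The number of members of $U_t$ whose last column is paired with such a row is hypergeometric, with mean at least $(\g-o(1))|U_t|$. Such a segment ends at a vertex of $R'_{t+1}$. If it avoids $V(\cL)$, then its level stays at most $t$ after its arc of level $0$. The $(t+1)$-segment with the same end then contains that arc. So w.h.p.\ $|U_{t+1}|\geq\g|U_t|/2$. For $t\leq0$ we pass from $U_t$ to $U_{t-1}$ in the same way, using the segments whose first row is paired with a column with $a<t$. This proves (a).

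For (b), let $t$ be the level of the last arc of $A$. Then $|t|\leq K$, and $A$ is the final run of a $t$-segment. If $(A,A')$ is linked then, by \eqref{alt}, the permutation leads from this segment to the one containing $A'$ through at most $m+1$ members of $U_t$. Given $\cF_t$ with $|U_t|\geq\g_1n$, this has probability $O(1/n)$. There are at most $n^2$ pairs of runs, and $O(n\la)$ of them lie within a switch. Now apply the Markov inequality.
\end{proof}

Let $Q$ be the union of the supports of the good switches. It is determined by $\cF_0$. By \eqref{alt} and the choice of level $0$, w.h.p.\ $|Q|\geq\kappa_1n/2$. Call a cycle of $M$ {\em missed} if it contains no segment from $Q$.

\begin{lemma}\label{missed}
There is an $h$, depending on $\e$ but not on $\om$, such that for large $n$ the probability that $\cE$ holds and the missed cycles have total length more than $h$ is at most $\e/2$.
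\end{lemma}
\begin{proof}
There are three kinds of missed cycle.

{\bf Case a:} The cycle meets $R'_0$. By Lemma \ref{swap} with $U=Q$, the conditional expectation of the total length of such cycles is at most $4/\kappa_1$.

{\bf Case b:} The cycle avoids both $R'_0$ and $V(\cL)$. Then it has no arc of level $0$. If it has an arc of level $t\in[-K,K]$, then it meets $R'_t$ and contains no member of $U_t$. By Lemmas \ref{swap} and \ref{mixing}, each $t$ contributes at most $2/\g_1$ in conditional expectation. The remaining cycles are covered by Lemma \ref{far} with parameter $0$.

None of these bounds depends on $\om$, and they determine $h$.

{\bf Case c:} The cycle avoids $R'_0$ and meets $V(\cL)$. By \eqref{alt} it has at most $m$ arcs of level $0$. Either it meets $R'_t$ for some $|t|\leq K$, or it has at most $(2K+1)m$ arcs with level in $[-K,K]$. By Lemmas \ref{swap} and \ref{far}, the total length of such cycles is $O_p(1)$ for fixed $\om$, and so it is less than $\sqrt\la$ w.h.p. But such a cycle meets a member of $\cL$ and is not itself in $\cL$. By {\bf P2}, w.h.p.\ there is none.
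\end{proof}

\subsection{Merging the cycles}
It remains to merge all the cycles that are not missed. We work under $\Pr^*$ and condition on $\cF_0$. Let $\sigma$ be the uniformly random permutation of the $r=\Theta(n)$ $0$-segments.

Flipping a good switch replaces its runs by new paths through inessential vertices, with the same set of first rows and the same set of last columns. No cycle is formed among inessential vertices, because the level falls at each of them. The runs lie on distinct segments, so the flip replaces $\sigma$ by $\sigma\tau$, where $\tau$ is a permutation of the support. Our last rule for discarding runs ensures that $\tau$ fixes no point of the support.

Moreover $\tau$ is odd. Indeed, regard a cover as a permutation of the vertices that fixes the uncovered ones. The flip multiplies this permutation by a cycle of even length, and it preserves the number of uncovered vertices. So it changes the parity of the number of cycles of the cover.

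Switches with disjoint supports can be flipped simultaneously. By Lemma \ref{mixing}(b), at most $n\la$ pairs of good switches have intersecting supports.

Condition also on the cycle type of $\sigma$. We can then think of a fixed permutation of $r$ positions, onto which the segments are placed uniformly at random. We reveal this placement gradually. W.h.p.\ there are at most $\la^2$ cycles. Call a cycle {\em short} if it has fewer than $r/\la^{10}$ positions, and {\em long} otherwise.

{\bf Phase 1:} Go round each short cycle from a random start until a segment of $Q$ is found. If there is none, the cycle is missed and we set it aside. W.h.p.\ at most $\la^3$ positions are revealed. For each segment $x$ that is found, flip the first good switch whose support contains $x$.

Each such $x$ is uniform on the unrevealed part of $Q$, so a given switch is selected with probability $O(\la/n)$. Two given selections therefore have intersecting supports with probability $O(\la^3/n)$. So w.h.p.\ all the selected supports are disjoint.

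Now reveal the positions of their other members, of which there are at most $\la^4$. The short cycles hold a fraction at most $\la^{-8}$ of the positions. So w.h.p.\ these members all lie on long cycles, and no two are within distance $r/\la^{10}$ along a cycle.

The new cycles are unions of stretches between consecutive support points. A stretch that goes round a short cycle to $x$ is followed by the stretch after $\tau(x)\neq x$, and this belongs to a long cycle. Hence after Phase 1 every cycle that was not set aside is long. Let $j\leq\la^{10}$ be the number of long cycles.

{\bf Phase 2:} There are $\Omega(n/\la)$ good switches. So we can greedily choose $\Omega(n/\la^3)$ of them with pairwise disjoint supports that avoid the supports used in Phase 1. From these form $\lceil n^{1/10}\rceil$ disjoint batches. Each batch has $\lceil\la^{30}\rceil$ or $\lceil\la^{30}\rceil+1$ switches, whichever number is congruent to $j-1$ modulo $2$. Test the batches one at a time, until one is found whose flip joins the $j$ long cycles into one.

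Condition on the earlier tests, and reveal only the {\em set} of $u$ positions occupied by the supports of the next batch. With probability $1-o(1)$, each long cycle contains at least $\la^{19}$ of them. Let $g$ be the permutation that takes each of these positions to the next one on its cycle. The batch acts as a uniformly random conjugate $\tau$ of a permutation with no fixed points. The test succeeds when $g\tau$ is a $u$-cycle. By our choice of parity, $g\tau$ has the sign of a $u$-cycle.

We use the classical character formula for this probability, see Stanley \cite{S}. Let $\chi_0,\dots,\chi_{u-1}$ be the hook characters of the symmetric group. The indicator of the $u$-cycles is $u^{-1}\sum_k(-1)^k\chi_k$, and so
\begin{equation}\label{hook}
\Pr(g\tau\text{ is a $u$-cycle})=\frac1u\sum_{k=0}^{u-1}(-1)^k\frac{\chi_k(g)\chi_k(\tau)}{\binom{u-1}k}.
\end{equation}
The terms $k$ and $u-1-k$ are equal, and the term $k=0$ is $1$. For a permutation with cycle lengths $\ell_i$ we have
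\[
\sum_k\chi_kx^k=(1+x)^{-1}\prod_i(1-(-x)^{\ell_i}).
\]
So $|\chi_k|$ is at most the number of sets of cycles with total length at most $k$. Thus $|\chi_k(g)|\leq1$ for $k<\la^{19}$, and $|\chi_k(g)|\leq2^{\la^{10}}$ for all $k$. For $1\leq k\leq u/2$,
\[
|\chi_k(\tau)|\leq k\binom{\lfloor u/2\rfloor}{\lfloor k/2\rfloor}\leq k\binom uk^{1/2}.
\]
Since $\binom{u-1}k\geq\frac12\binom uk$ and $\binom uk\geq\max\set{u,2^k}$ in this range, these terms sum to $o(1)$. So \eqref{hook} equals $(2+o(1))/u$. As $u=O(\la^{31})$, w.h.p.\ some batch succeeds.

The procedure $\Merge(D,\om)$ consists of the construction in Section \ref{model} followed by these two phases. It gives up if a step cannot be carried out, if a degree exceeds $\la$, or if $\cL$ has more than $\sqrt\la$ members. It therefore runs in polynomial time.

W.h.p.\ on $\cE$, it produces an optimal cover that consists of one long cycle together with missed cycles of $M$. By Lemma \ref{missed} we may assume that the missed cycles have total length at most $h$. Every cycle of $M$ is longer than $\om$, so there are no missed cycles when $\om\geq h$. The total failure probability is at most $3\e/4+o(1)$. \qed

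\appendix
\section{Proof that there are countably many profiles}
We prove Lemma \ref{countable} in three parts.
\begin{enumerate}[(a)]
\item Uncountably many profiles would give an analytic family of orbits joining two saddles.
\item When such a family is continued along a Brownian path, it stops converging to the second saddle within a finite time.
\item Applying (b) in both directions gives a contradiction.
\end{enumerate}

\subsection{An analytic family of orbits}
In this appendix put $X_k=cx_k$ and $Y_k=cy_k$. Then \eqref{rec} becomes
\begin{equation}\label{REC}
X_k=ce^{-Y_k}(1-e^{-X_{k-1}}),\qquad Y_k=ce^{-X_k}(1-e^{-Y_{k+1}}).
\end{equation}
For real solutions this says that $(X_{k+1},Y_{k+1})=T(X_k,Y_k)$, where
\[
T(X,Y)=\Big((c-Ye^X)(1-e^{-X}),\ -\log(1-Ye^X/c)\Big).
\]
The {\em reflection} $(X_k,Y_k)\mapsto(Y_{-k},X_{-k})$ preserves \eqref{REC}. So $T$ is locally invertible, and a real solution is determined by any one of its terms.

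At a fixed point with $X,Y\neq0$ we have $X/(e^X-1)=ce^{-X-Y}=Y/(e^Y-1)$, and so $X=Y$. Hence the fixed points in $[0,c]^2$ are $(0,0)$, $(c\rho,0)$, $(0,c\rho)$ and finitely many points $(X^*,X^*)$ with $X^*>0$. By monotonicity, a profile converges to a fixed point at each end.

We claim that a non-constant profile cannot converge to $(X^*,X^*)$. Put $q=X^*/(e^{X^*}-1)<1$. The derivative of $T$ at this point has determinant $1$ and trace $q+(1-X^{*2})/q$. The trace is less than $2$, because $X^*+q>1$. Suppose that the profile converges to this point. Rescale its displacements from the point, and take a subsequential limit of their shifts. This gives a non-zero two-sided orbit of the derivative in which each coordinate has constant sign. The absolute values $d_k$ of either coordinate satisfy $d_{k+1}+d_{k-1}=\text{trace}\cdot d_k$. They form a non-negative concave sequence on $\mathbb Z$. Such a sequence is constant, and hence zero, a contradiction.

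If $Y_k\equiv0$ then $X_k=c(1-e^{-X_{k-1}})$, and this sequence cannot decrease from $c\rho$ to $0$. The case $X_k\equiv0$ is its reflection. So every non-constant profile runs from $(c\rho,0)$ to $(0,c\rho)$.

The point $(c\rho,0)$ is a saddle with eigenvalues $\Lambda=e^{c\rho}/c>1$ and $1/\Lambda$. Its unstable eigenvector is $(-\zeta,1)$ for some $\zeta>0$. By Poincar\'e's theorem, its local unstable manifold has an analytic parametrization $P(z)$, $|z|<r$, which is real for real $z$ and satisfies
\[
P(0)=(c\rho,0),\qquad P'(0)=(-\zeta,1),\qquad T(P(z))=P(\Lambda z)\quad(|z|<r/\Lambda).
\]
Let $\bar P$ be $P$ with its two coordinates exchanged. By reflection, $\bar P$ parametrizes the local stable manifold of $(0,c\rho)$.

Suppose now that there are uncountably many profiles. Then for some $N$ there are uncountably many $z\in(0,r)$ for which $T^N(P(z))$ lies on this local stable manifold. Choose one of them that is a condensation point of the others. By the identity theorem there is an analytic function $w$ near this point such that
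\begin{equation}\label{connect}
T^k(P(z))=\bar P(\Lambda^{-k}w(z))\quad\text{for all }k\geq N.
\end{equation}
Since $T$ is locally invertible, $w$ is not constant. Fix a nearby point $z_0$ with $w'(z_0)\neq0$.

Define a {\em family} to be a sequence $(X_k,Y_k)_{k\in\mathbb Z}$ of germs of analytic functions, at a common point of $\mathbb C$, that satisfies \eqref{REC} and equals $P(\Lambda^kz)$ for all sufficiently negative $k$. The orbits in \eqref{connect} form a family at $z_0$. Their reflections, as functions of $w$, form a family at $w(z_0)$.

\subsection{Continuation along a Brownian path}
\begin{lemma}\label{brown}
Start a planar Brownian motion $z(s)$ at the base point of a family. Almost surely, every $X_k$ and $Y_k$ can be continued analytically along the whole path. Almost surely there is also a finite time $s_0$ such that $\max_{s\leq s_0}|X_k|\geq1$ for all large $k$.
\end{lemma}
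\begin{proof}
For very negative $k$, the functions can be continued throughout the disc $|z|<r\Lambda^{-k}$. The only obstruction in passing from $k$ to $k+1$ is a zero of $c-Y_ke^{X_k}$. An analytic function has countably many branches, so such zeros occur at only countably many values of $z$. The path almost surely avoids them. This proves the first statement.

Fix a large constant $A$. Call a time interval {\em $k$-active} if $\Re X_{k-1}\geq A$ and $\Re X_k\geq A$ throughout it, and $\Im X_k$ varies over a range of length at least $6\pi$.

{\bf Step 1:} {\em A $k$-active interval contains a $(k+1)$-active interval.}\\
On the interval, \eqref{REC} gives $|e^{-Y_k}|\geq A/2c$, and so $\Re Y_k\leq-1$. Also
\begin{equation}\label{growth}
X_{k+1}=e^{X_k}\,(ce^{-X_k}-Y_k)\,(1-e^{-X_k}).
\end{equation}
The last two factors have real part at least $1/2$. So $|X_{k+1}|\geq e^A/4$, and a continuous argument of $X_{k+1}$ stays within $\pi$ of $\Im X_k$. This argument varies by at least $4\pi$. There is therefore a subinterval on which $X_{k+1}$ crosses the sector $0\leq\arg\leq\pi/4$ from one side to the other. On it $\Re X_{k+1}\geq e^A/8$, and $\Im X_{k+1}$ varies by at least $e^A/8$. This proves the claim.

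So it is enough to find one active interval.

{\bf Step 2:} {\em Some fixed path $\Pi$ has an active interval.}\\
Consider the functions $T^k(P(z))$ for small real $z<0$, and put $V=-Y$. In these coordinates $T$ is
\[
(X,V)\mapsto\big((c+Ve^X)(1-e^{-X}),\ \log(1+Ve^X/c)\big).
\]
For $X,V>0$ it has no singularity and no fixed point, and both of its coordinates increase with both variables. By the form of $P'(0)$, $X_k$ and $V_k$ increase with $k$ and have positive derivatives with respect to $-z$. So $X_k\to\infty$. Moreover
\[
|X'_{k+1}|\geq V_ke^{X_k}(1-e^{-X_k})|X_k'|,
\]
and so $|X_k'|\to\infty$.

Fix a small $z_1<0$. Choose $k$ and a disc $\Delta$ about $z_1$ such that all functions of index at most $k$ are analytic on $\Delta$, and $\Re X_{k-1},\Re X_k>2A$ there. As in \eqref{growth}, $X_{k+1}$ and $Y_{k+1}$ are analytic on $\Delta$, and $|X_{k+1}|\geq e^{2A}/4$. If $|\Im X_{k+1}|\leq7\pi$ throughout $\Delta$, then $\Re X_{k+1}>2A$ on $\Delta$, and we repeat the argument with $k+1$ in place of $k$.

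This cannot go on for ever, because a bound on $\Im X_k$ in $\Delta$ gives a bound on $X_k'(z_1)$. So for some $k$ there is a line segment from $z_1$ on which $\Re X_{k-1},\Re X_k>2A$ and $|\Im X_k|$ goes from $0$ to $7\pi$.

Let $\Pi$ start at a negative point of the disc $|z|<r\Lambda^{-k}$, follow the real axis to $z_1$, and then follow this segment. Continue the functions $P(\Lambda^jz)$, $j\leq k$, along $\Pi$ or along any path uniformly close to $\Pi$. The continuation has a $k$-active interval.

{\bf Step 3:} {\em The Brownian path has an active interval.}\\
Let $m$ be large. Until the path leaves the disc $|z|<r\Lambda^{m-k}$, the members of the family with index $j\leq k-m$ are equal to $P(\Lambda^jz)$. Consider the first time that the path reaches half the radius of this disc. From there it may move within the disc to the start of $\Lambda^m\Pi$, and then follow $\Lambda^m\Pi$ closely. By scale and rotation invariance, this has conditional probability at least a positive constant that does not depend on $m$. When it happens there is a $(k-m)$-active interval.

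The attempt is decided before $|z|$ grows by more than a fixed factor. So it can be repeated for infinitely many $m$, and almost surely some attempt succeeds.
\end{proof}

\subsection{The contradiction}
Run a Brownian motion $z(s)$ from $z_0$. Let $s^*$ be the supremum of the times up to which $w$ can be continued along it.

On a compact subinterval of $[0,s^*)$ the function $w$ is bounded. So \eqref{connect} persists there for large $k$, and $X_k\to0$ uniformly. By Lemma \ref{brown}, $s^*<\infty$ almost surely.

Suppose that $w$ were bounded on $[0,s^*)$. The first coordinate $\bar P_1$ of $\bar P$ is invertible near $0$, so for one large $k$ we would have $w=\Lambda^k\bar P_1^{-1}(X_k)$ on $[0,s^*)$, with $X_k$ uniformly small. Since $X_k$ continues beyond $s^*$, so would $w$. Hence $w$ is almost surely unbounded on $[0,s^*)$.

By L\'evy's conformal invariance theorem, $w(z(s))$, $s<s^*$, is a time change of a planar Brownian motion. As it is unbounded, this Brownian motion is run for all time. Apply Lemma \ref{brown} to it and to the reflected family. The identities that relate the two families persist under analytic continuation, and so
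\[
\sup_{s<s^*}|Y_{-k}|\geq1\quad\text{for all large }k.
\]
But $z(s)$ is bounded on $[0,s^*]$. So $(X_{-k},Y_{-k})=P(\Lambda^{-k}z(s))$ on this interval for all large $k$, and $Y_{-k}\to0$ uniformly. This contradiction proves Lemma \ref{countable}. \qed

\end{document}
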